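\documentclass[12pt,twoside]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem*{appthm}{Theorem A}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}

\title[Murphy's law for limits of ACM curves]
{Local equations of the Hilbert scheme of space curves and
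Murphy's law for limits of ACM curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the Hilbert scheme of smooth connected curves in $\PP^3$.
Given an arbitrary singularity $X$ of finite type over $\mathbb Z$,
we construct a curve $C$ lying on exactly two irreducible components of $H$.
Both are generically reduced with support smooth at $[C]$,
and their scheme-theoretic intersection is $X$ up to a smooth factor.
We also determine the complete local ring of $H$ at $[C]$, nilpotents included:
it is defined by the product of the ideals of the two branches.
The intersection is the boundary of the locus of arithmetically
Cohen--Macaulay curves, so this boundary satisfies Murphy's law
in every characteristic.
In characteristic zero, the closure of the same locus acquires
every reduced equidimensional singularity defined over $\mathbb Q$.
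\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $H$ of smooth connected curves in $\PP^3$
has two classical kinds of singular points.
Mumford \cite{Mumford} found a component which is everywhere non-reduced.
Sernesi \cite{Sernesi} found a curve lying on two components;
it is a limit of arithmetically Cohen--Macaulay (ACM) curves.
The ACM curves themselves form a smooth open subscheme of $H$
by a theorem of Ellingsrud \cite{Ellingsrud}.

When the dimension of the ambient projective space is allowed to vary,
Vakil \cite{Vakil} proved that the Hilbert scheme of smooth curves
satisfies {\em Murphy's law}: up to smooth factors,
it contains every singularity of finite type over $\mathbb Z$.
He asked what happens in $\PP^3$.
We study the following form of the problem.

\begin{ques}\label{question}
Can arbitrary equations enter into the local structure of $H$?
In particular, how badly can two generically reduced components meet,
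and how bad can the boundary of the ACM locus be?
\end{ques}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$.
Put $\Lambda=k$ if $p=0$, and let $\Lambda$ be the ring of Witt vectors of $k$
if $p>0$. We regard $H$ as a scheme over $\Lambda$.
For complete local $\Lambda$-algebras we write $R\sim R'$ if
$R[[u_1,\dots,u_i]]\cong R'[[u_1,\dots,u_j]]$ for some $i$ and $j$.

Let $X$ be any scheme of finite type over $\mathbb Z$, and take a $k$-point at
which $X$ is not smooth over $\mathbb Z$.
Write the complete local ring of $X_\Lambda$ at this point as
\begin{equation}\label{eqn:R}
R=\Lambda[[x_1,\dots,x_e]]/(f_1,\dots,f_r)
\end{equation}
with $e$ and $r$ minimal.

\begin{thm}[Main Theorem]\label{thm:main}
For every such $R$ there exists a smooth connected curve
$C\subset\PP^3_k$ with the following properties.
\begin{enumerate}
\item There are finite $($possibly empty$)$ sets of variables $w,y,z$ such that
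$$
\widehat{\OO}_{H,[C]}\ \sim\
\frac{\Lambda[[x_1,\dots,x_e,t_1,\dots,t_r,w,y,z]]}
{(t_1,\dots,t_r,\,w,\,y)\cdot(t_1-f_1,\dots,t_r-f_r,\,w,\,z)}.
$$
\item Exactly two irreducible components $W_1,W_2$ of $H_{\mathrm{red}}$
contain $[C]$. In a neighborhood of $[C]$, the schemes $W_1$, $W_2$ and
$H\setminus(W_1\cap W_2)$ are smooth over $\Lambda$,
and the locus of ACM curves is $W_2\setminus W_1$.
\item The scheme-theoretic intersection satisfies
$\widehat{\OO}_{W_1\cap W_2,[C]}\sim R$.
\end{enumerate}
\end{thm}

Thus Murphy's law holds, with its full scheme structure and over $\mathbb Z$,
for intersections of two generically reduced components of $H$
and for the boundary of the ACM locus.
The type of $R$ is recovered from the ring in (1)
by dividing by the sum of its two minimal primes.
In this sense the classification of the singularities of $H$
contains the classification of all singularities.
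We do not prove that $\widehat{\OO}_{H,[C]}\sim R$ for some curve $C$,
so Vakil's question in its literal form is not settled here.

A usual way to find a singular point of $H$ is to compute
the cup product obstruction of a first order deformation,
as Nasu \cite{Nasu} did for curves on a smooth cubic surface.
This gives the quadratic parts of the local equations.
For Theorem \ref{thm:main} we need the equations to all orders,
and we get them in a different way.
Let $S=k[X_0,\dots,X_3]$ and let $S/I$ be a graded quotient of finite length.
We attach to it a vector bundle $E$ on $\PP^3$ with $h^1(E)=1$,
whose deformation theory is that of a smooth curve with Rao module $S/I$.
Over the versal deformation ring $B$ of $E$,
the cohomology of the versal bundle is computed by a complex
$$
B^{h^0(E)}\overset{\tau}{\longrightarrow}B
\overset{\delta}{\longrightarrow}B^{h^2(E)} .
$$
Since the middle term has rank one, each entry of $\tau$
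annihilates each entry of $\delta$.
The bundle $E$ has both a resolution and a monad by sums of line bundles.
The resolution deforms exactly along $\tau=0$,
and the monad exactly along $\delta=0$.
We show that both loci are smooth and that they meet along the
space of graded deformations of $I$.
If $\Hom_S(I,S/I)$ vanishes in degree $-4$,
then $\delta\tau=0$ is the {\em only} obstruction
(Proposition \ref{prop:core}).
In \S 4 we encode any singularity in such an ideal $I$,
using a chain of unions of lines and conics.

Several ingredients have antecedents.
Rao \cite{Rao} constructed smooth curves with any given Rao module, up to shift,
and Martin-Deschamps and Perrin \cite{MDP} related deformations of a curve with
constant cohomology to deformations of its module.
Ballico and Bolondi \cite{BB} showed that every liaison class contains
limits of ACM curves; smooth limits are discussed by
Ellia and Hartshorne \cite{EH}.
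The work closest to ours is that of Kleppe \cite{Kleppe06,Kleppe12},
who used composites of maps between cohomology modules as obstructions
and studied the components through curves with Rao module of small diameter.
Our curves have Rao modules of large diameter.
See Remark \ref{rem:graded} for earlier results on graded ideals.
In the Appendix we determine which singularities occur on
the closure of the ACM locus in characteristic zero.

\section*{Notation and Conventions}

The letters $A,A'$ denote Artin local $\Lambda$-algebras with residue field $k$.
A {\em small extension} is a surjection $A'\to A$ with kernel isomorphic to $k$.
Deformations are always flat.
For hulls and smooth morphisms of functors of Artin rings we follow
\cite{Schlessinger}.
A smooth morphism is surjective on $A$-points.
If a pro-representable functor maps smoothly to a functor with hull $B$,
then its ring is a power series ring over $B$.
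A {\em split bundle} is a direct sum of line bundles on $\PP^3$.
We use one symbol for a graded free $S$-module, the associated split bundle,
and their trivial deformations.
We put $H^i_*(F)=\bigoplus_j H^i(F(j))$.
The {\em Rao module} of a curve $C$ is $H^1_*(\II_C)$,
and $C$ is ACM if this module is zero.

\section{Preliminaries}

\subsection{}
Two standard facts will be used throughout.
Let $\FF'$ and $\GG'$ be deformations over $A'$ of coherent sheaves $F$ and $G$
on $\PP^3$, and let $\FF,\GG$ be their restrictions along a small extension
$A'\to A$.
\begin{enumerate}
\item[(a)] If $\Ext^{i+1}(F,G)=0$, then
$\Ext^i(\FF',\GG')\to\Ext^i(\FF,\GG)$ is surjective.
\item[(b)] A map $\FF'\to\GG'$ which is injective on the closed fiber
is injective with flat cokernel.
A map which is surjective on the closed fiber is surjective with flat kernel.
\end{enumerate}

\begin{lem}\label{lem:presentation}
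Let $0\to P_1\to P_0\to F\to0$ be exact with $P_0,P_1$ split.
Then any deformation $0\to P_1\to P_0\to\FF\to0$ of this sequence
lifts to an exact sequence $0\to P_1\to P_0\to\FF'\to0$.
\end{lem}
\begin{proof}
We have $H^1_*(F)=0$, so $P_0\to\FF$ lifts to $\FF'$ by (a).
The kernel of the lift is flat over $A'$ and restricts to $P_1$ over $A$.
This identification lifts to an isomorphism because $\Ext^1(P_1,P_1)=0$.
\end{proof}

Now suppose that $h^1(F)=1$, and let $\FF$ be a deformation of $F$ over a
Noetherian local ring $B$.
The cohomology of $\FF$ is computed, compatibly with base change,
by a minimal complex
\begin{equation}\label{eqn:complex}
B^{h^0(F)}\overset{\tau}{\longrightarrow}B
\overset{\delta}{\longrightarrow}B^{h^2(F)}\longrightarrow B^{h^3(F)},
\end{equation}
which is unique up to isomorphism.
Let $\fa_1(\FF)$ and $\fa_2(\FF)$ be the ideals generated by the entries of
$\tau$ and of $\delta$. Then
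\begin{equation}\label{eqn:product}
\fa_1(\FF)\,\fa_2(\FF)=0,
\end{equation}
and Nakayama's lemma gives
\begin{equation}\label{eqn:criterion}
\fa_i(\FF)=0\iff H^{i-1}(\FF)\to H^{i-1}(F)\ \text{is surjective}
\qquad(i=1,2).
\end{equation}

\subsection{}
We pass from bundles to curves by taking degeneracy loci
(cf. \cite{Kleiman}, \cite{Rao}).

\begin{lem}\label{lem:curve}
Let $E$ be a globally generated vector bundle on $\PP^3$ with
$h^1(E)=1$ and $H^1(E(j))=0$ for $j<0$.
Let $B$ be the hull of its deformation functor, with versal bundle $\EE_B$.
Then there exist a smooth connected curve $C$, integers $m,n>0$ and an
exact sequence
\begin{equation}\label{ses:curve}
0\longrightarrow\OO(-n)^{\rho}\overset{\sigma}{\longrightarrow}E
\longrightarrow\II_C(m)\longrightarrow0
\end{equation}
such that the deformation functor of the pair $(E,\sigma)$ is smooth both over
that of $E$ and over that of $C\subset\PP^3$.
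Consequently there is an isomorphism
$B[[u]]\cong\widehat{\OO}_{H,[C]}[[u']]$ for suitable sets of variables $u,u'$.
For $i=1,2$, it identifies the ideals generated by $\fa_i(\EE_B)$ and
$\fa_i(\II_{\mathcal C}(m))$, where $\mathcal C$ is the universal curve.
\end{lem}
\begin{proof}
Let $\rho+1\ge2$ be the rank of $E$.
Choose $n>0$ with $H^1(E(n))=H^2(E^\vee(-n))=0$.
The sections of $E(n)$ generate its $1$-jets at every point.
Among the $1$-jets of $(\rho+1)\times\rho$ matrices at a point,
consider those whose degeneracy scheme contains the point and is not
a smooth curve there.
They have either corank at least two (codimension $6$),
or corank one and a $2\times3$ derivative of rank less than two
(codimension $2+2$).
Hence a general $\sigma$ degenerates along a smooth curve $C$,
which is non-empty since $H^1(E)\neq0$.
This gives \eqref{ses:curve} with $m=c_1(E)+n\rho>0$.
As $H^1(\II_C)=H^1(E(-m))=0$, the curve is connected.

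Forgetting $\sigma$ is smooth by (a).
For a deformation $(\EE,\sigma)$, exterior product with the components of
$\sigma$ defines $\Coker\sigma\to\OO(m)$.
By (b), this identifies $\Coker\sigma$ with $\II_{\mathcal C}(m)$ for a
deformation $\mathcal C$ of $C$.
Suppose that $\mathcal C'$ lifts $\mathcal C$ along a small extension.
The group $\Ext^2(\II_C(m),\OO(-n))$ injects into $H^2(E^\vee(-n))=0$.
By (a), the extension $\EE$ therefore lifts to an extension of
$\II_{\mathcal C'}(m)$ by $\OO(-n)^\rho$.
The curve associated with the lifted pair is $\mathcal C'$,
because the ideal of a local complete intersection of codimension two
is its own first Fitting ideal.
So the second morphism is smooth too.

Adjoining to $B$ the coordinates of $\sigma$ in the free module
$H^0(\EE_B(n))^\rho$, we get a ring $B[[u]]$ which is formally smooth over
$\widehat{\OO}_{H,[C]}$.
For every deformation of the pair we have
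$H^i(\EE)=H^i(\II_{\mathcal C}(m))$ for $i=0,1$.
The last assertion thus follows from \eqref{eqn:criterion}.
\end{proof}

\subsection{}
An {\em incidence scheme} is a locally closed subscheme of a product of copies
of $\PP^2_{\mathbb Z}$ and its dual.
It parametrizes distinct points $p_i$ and distinct lines $l_j$ such that
$p_1,\dots,p_4$ are the standard projective frame and,
for each pair $(i,j)$, either $p_i\in l_j$ or $p_i\notin l_j$ is prescribed.
We need the following form of Mn\"ev--Sturmfels universality.

\begin{thm}[Lee--Vakil \cite{LV}]\label{thm:mnev}
Let $R$ be the complete local ring of $X_\Lambda$ at a $k$-point,
where $X$ is of finite type over $\mathbb Z$.
Then $R\sim\widehat{\OO}_{Z_\Lambda,q}$
for some incidence scheme $Z$ and some $q\in Z(k)$.
\end{thm}

Indeed, \cite{LV} covers $X$ by smooth morphisms from open subschemes of
incidence schemes, and a $k$-point lifts along such a cover.

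\section{Deformations of curves with cyclic Rao module}

Let $I\subsetneq S$ be a homogeneous ideal such that $M:=S/I$ has finite length.
A {\em graded deformation} of $I$ over $A$ is a homogeneous ideal of
$A[X_0,\dots,X_3]$ which has flat quotient and reduces to $I$.
Graded deformations are pro-represented by a ring $R_I$,
the complete local ring of the graded Hilbert scheme \cite{HS} at $I$.
This section is occupied by the proof of the following result.

\begin{prop}[Core Proposition]\label{prop:core}
There exist a smooth connected curve $C$ whose Rao module is a shift of $M$,
a neighborhood $U$ of $[C]$ in $H$, and closed subschemes $W_1,W_2\subset U$
through $[C]$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}
\item $W_1$ and $W_2$ are irreducible and smooth over $\Lambda$,
and the product of their ideals in $\OO_U$ is zero.
\item The locus of ACM curves in $U$ is $W_2\setminus W_1$.
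\item $W_2\not\subset W_1$, and $\widehat{\OO}_{W_1\cap W_2,[C]}\sim R_I$.
\item Suppose that $\Hom_S(I,M)_{-4}=0$.
Then a power series ring over $\widehat{\OO}_{H,[C]}$ is isomorphic to
$Q/\fb_1\fb_2$, where $Q$, $Q/\fb_1$ and $Q/\fb_2$ are power series rings over
$\Lambda$, and $\fb_i$ defines the inverse image of $W_i$.
\end{enumerate}
\end{prop}

Take the minimal free resolution
$$
0\longrightarrow L_4\overset{d_4}{\longrightarrow}L_3
\overset{d_3}{\longrightarrow}L_2\overset{d_2}{\longrightarrow}L_1
\overset{d_1}{\longrightarrow}S\longrightarrow M\longrightarrow0 .
$$
The associated complex of split bundles is exact.
Let $G=\ker d_2=\Coker d_4$, a vector bundle on $\PP^3$.
The complex and Serre duality give
\begin{equation}\label{eqn:G}
H^1_*(G)=0,\qquad H^2_*(G)\cong M,\qquad
\Ext^1(G,\OO(j))\cong (M_{-4-j})^\vee=0\quad(j\ge0).
\end{equation}
Let $N$ be a sum of copies of $\OO$ and $\OO(1)$,
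and let $\alpha:L_2\to N$ be injective on every fiber.
We define $E$ to be the cohomology of the monad
\begin{equation}\label{eqn:monad}
L_2\xrightarrow{\ (d_2,\alpha)\ }L_1\oplus N\xrightarrow{\ (d_1,0)\ }\OO .
\end{equation}
Since $d_2$ maps onto $\ker d_1$ with kernel $G$, there is also an exact sequence
\begin{equation}\label{ses:resolution}
0\longrightarrow G\overset{\alpha}{\longrightarrow}N\longrightarrow E
\longrightarrow0 .
\end{equation}
So $E$ is a globally generated bundle with $H^1_*(E)\cong M$ and $H^3(E)=0$.
Let $C$, $m$ and $B$ be as in Lemma \ref{lem:curve}.
Then $H^1(\II_C(m+j))\cong M_j$ for all $j$.
On a neighborhood $U$ of $[C]$, we let $W_i$ be the subscheme defined by
$\fa_i(\II_{\mathcal C}(m))$.

We call $\alpha$ {\em universal} if $N=\OO^v$ and the components of $\alpha$
form a basis of $\Hom(L_2,\OO)$.
Such a map is injective on fibers because $L_2^\vee$ is globally generated.
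The proposition will be proved with this choice.
Parts (i) and (ii) hold for every $\alpha$, which will be used in the Appendix.

\subsection{}
We first describe the two branches.
Let $D$ be the deformation functor of $E$, and let $D_i\subset D$ be the
subfunctor defined by $\fa_i(\EE)=0$.
Write $\fa_i=\fa_i(\EE_B)$.
The functors $D_i$ and $D_1\cap D_2$ have hulls $B/\fa_i$ and $B/(\fa_1+\fa_2)$.

\begin{claim}\label{claim:D1}
The elements of $D_1(A)$ are the cokernels of the deformations
$\GG\to N$ of $G\to N$, where $\GG$ is the cokernel of a deformation of $d_4$.
The functor $D_1$ is unobstructed.
\end{claim}
\begin{proof}
The map $H^0(N)\to H^0(E)$ is surjective by \eqref{eqn:G},
so these cokernels belong to $D_1(A)$ by \eqref{eqn:criterion}.
Conversely, let $\EE\in D_1(A)$. Then $N\to E$ lifts to $\EE$.
On the summands $\OO$ this is \eqref{eqn:criterion},
and on the summands $\OO(1)$ it follows from $H^1(E(-1))=0$.
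The kernel $\GG$ is a deformation of $G$, so it has the stated form by
Lemma \ref{lem:presentation}.
Given a small extension, we lift $\GG$ by lifting its matrix arbitrarily.
Then $\GG\to N$ lifts because $\Ext^1(G,N)=0$.
\end{proof}

Let $\mathcal M(A)$ be the set of quadruples $(d_1',d_2',\alpha',t)$ of maps
over $A$ which reduce to $(d_1,d_2,\alpha,0)$ and satisfy
\begin{equation}\label{eqn:monad equation}
d_1'd_2'+t\alpha'=0,\qquad t\in\Hom(N,\OO).
\end{equation}
These are the deformations of the monad \eqref{eqn:monad}.
The functor $\mathcal M$ is pro-representable.

\begin{claim}\label{claim:D2}
Taking the cohomology of a monad defines a smooth morphism $\mathcal M\to D_2$.
The inverse image of $D_1$ is defined by $t=0$.
\end{claim}
\begin{proof}
For an element of $\mathcal M(A)$ with cohomology $\EE$,
put $\FF=\Coker(d_2',\alpha')$. We have an extension
\begin{equation}\label{ses:extension}
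0\longrightarrow\EE\longrightarrow\FF\longrightarrow\OO\longrightarrow0 .
\end{equation}
Its class $\epsilon\in H^1(\EE)$ reduces to a generator of $H^1(E)$,
so $\EE\in D_2(A)$.
The summands of $L_1$ and $L_2$ are negative.
Hence $H^0(\FF)=H^0(N)$, and $H^0(\EE)$ is the kernel of $t:H^0(N)\to A$.
Therefore $\EE\in D_1(A)$ if and only if $t=0$.

Let $\EE'\in D_2(A')$ lift $\EE$ along a small extension.
Since $\delta=0$ for $\EE'$, the complex \eqref{eqn:complex} shows that
$H^1(\EE')\to H^1(\EE)$ is surjective.
A lift of $\epsilon$ gives a lift $0\to\EE'\to\FF'\to\OO\to0$ of
\eqref{ses:extension}.
By Lemma \ref{lem:presentation}, the presentation
$0\to L_2\to L_1\oplus N\to\FF\to0$ lifts to $\FF'$.
Composing with $\FF'\to\OO$, we obtain a lift of the given monad
whose cohomology is $\EE'$.
\end{proof}

\begin{claim}\label{claim:intersection}
Let $\mathcal P$ be the functor of pairs $(d_1',d_2')$ deforming $(d_1,d_2)$
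with $d_1'd_2'=0$. Then $\mathcal P$ is smooth over the functor of graded
deformations of $I$, and $B/(\fa_1+\fa_2)\sim R_I$.
\end{claim}
\begin{proof}
For such a pair all relations among the generators of $I$ lift.
So $\Coker d_1'$ is flat, and $d_2'$ generates the relations of $d_1'$.
Suppose that the ideal $\operatorname{im}d_1'$ is lifted flatly along a small
extension. Then its generators lift, and by flatness so do their relations.
This proves the smoothness.
The subfunctor $t=0$ of $\mathcal M$ is smooth over $\mathcal P$,
since there is no condition on $\alpha'$.
It is also smooth over $D_1\cap D_2$ by Claim \ref{claim:D2}.
\end{proof}

For any $\alpha$, Claim \ref{claim:D1} and Lemma \ref{lem:curve} show that
$W_1$ is smooth at $[C]$, and the product of the two ideals is zero by
\eqref{eqn:product}.
These are the assertions of (i) which are independent of $\alpha$;
the smoothness of $W_2$ requires the universal choice.

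So let $\alpha$ be universal.
Then $t\mapsto t\alpha'$ is an isomorphism $\Hom(N,\OO)\to\Hom(L_2,\OO)$
over every $A$.
Equation \eqref{eqn:monad equation} determines $t$ and leaves
$d_1',d_2',\alpha'$ free.
Hence $\mathcal M$ and $D_2$ are unobstructed.
Moreover $t$ does not vanish identically, because $d_1'd_2'$ does not.
After shrinking $U$, we obtain (i) and (iii) from Lemma \ref{lem:curve} and
Claim \ref{claim:intersection}.

\subsection{}
We prove (ii), for arbitrary $\alpha$. We may assume that $U$ is affine.
By \eqref{eqn:product} we have $U=W_1\cup W_2$ as sets.
The Rao modules of the curves in $U$ vanish outside a fixed finite set of
degrees.

Over $W_2$, the generator of $H^1(\II_C(m))$ extends to a class $\epsilon$
on the whole family.
For every $j\in\mathbb Z$, the multiples of $\epsilon$ by forms of degree $j$
span $H^1(\II_C(m+j))$.
By cohomology and base change and Nakayama's lemma,
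the same holds at all points of $W_2$ near $[C]$.
At a point outside $W_1$ we have $\tau\ne0$, so $H^1$ vanishes in degree $m$.
It then vanishes in every degree, and the curve is ACM.

It remains to see that no curve of $W_1$ near $[C]$ is ACM.
Let $b$ be the largest degree with $M_b\ne0$.
The module $M$ is $b$-regular, so $L_3$ is generated in degrees at most $b+3$,
and $H^3(L_3(b))=0$.
Let $\mathcal C$ be a deformation of $C$ over $A$ inside $W_1$.
It comes from some $\EE\in D_1(A)$, and Claim \ref{claim:D1} gives
$$
H^1(\II_{\mathcal C}(m+b))\cong H^1(\EE(b))\cong H^2(\GG(b))
\cong H^3(\PP^3_A,L_4(b)).
$$
This is a free $A$-module of rank $\dim M_b$.
Consider the minimal complex computing the cohomology of
$\II_{\mathcal C}(m+b)$ over $\OO_{W_1,[C]}$.
Comparing lengths, we find that its differentials into and out of degree one
vanish over every Artin quotient. Hence they are zero.
So $h^1$ in degree $m+b$ equals $\dim M_b>0$ at all points of $W_1$ near $[C]$.
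This proves (ii).

\subsection{}
We now show that there are no obstructions besides \eqref{eqn:product}.
In this subsection $\alpha$ is universal and $\Hom_S(I,M)_{-4}=0$.

\begin{lem}\label{lem:injective}
The cup product map $\Ext^2(E,E)\to\Hom(H^0(E),H^2(E))$ is injective.
\end{lem}
\begin{proof}
The sequence \eqref{ses:resolution} induces an exact sequence
$$
\Ext^1(N,E)\overset{\gamma}{\longrightarrow}\Ext^1(G,E)\longrightarrow
\Ext^2(E,E)\longrightarrow\Ext^2(N,E).
$$
The last map is the cup product with the $v$ sections defining $N\to E$.
Thus it is enough to show that $\gamma$ is surjective.

By \eqref{eqn:G}, every map $L_4\to E$ lifts to $N$, and every map $L_4\to N$
extends to $L_3$. So $\Hom(L_3,E)\to\Hom(L_4,E)$ is surjective.
As $\Ext^1(L_i,E)=\Hom_S(L_i,M)_0$, we get
$$
\Ext^1(G,E)=\ker\bigl(\Hom_S(L_3,M)_0\longrightarrow\Hom_S(L_4,M)_0\bigr).
$$
In these terms $\gamma$ sends $\varphi\in\Hom_S(N,M)_0$ to $\varphi\alpha d_3$.
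Every homomorphism $L_2\to M$ of degree zero lifts to $S$,
and hence factors through the universal map $\alpha$.
Therefore
$$
\Coker\gamma\cong\Ext^3_S(M,M)_0 .
$$
The dual of $L_\bullet$ is a free resolution of $M^\vee(4)$,
where $M^\vee$ is the graded $k$-dual. Hence
$$
\Ext^3_S(M,M)\cong\Tor_1^S(M^\vee,M)(4)\cong\Ext^1_S(M,M)^\vee(4).
$$
Since $\Ext^1_S(M,M)\cong\Hom_S(I,M)$,
the cokernel of $\gamma$ is dual to $\Hom_S(I,M)_{-4}=0$.
\end{proof}

\begin{lem}\label{lem:lifting}
Let $\EE\in D(A)$ and let $A'\to A$ be a small extension.
If the complex \eqref{eqn:complex} of $\EE$ lifts to a complex of free
$A'$-modules, then $\EE$ lifts to $A'$.
\end{lem}
\begin{proof}
Trivialize $\EE$ on a finite affine covering,
and lift its transition matrices to matrices $g_{ij}$ over $A'$.
The differences $g_{ij}g_{jl}-g_{il}$ represent the obstruction
$o\in\Ext^2(E,E)$.
Write each \v Cech cochain in the trivialization belonging to its first index.
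Then the $g_{ij}$ define a lift $\tilde\partial$ of the \v Cech differential
$\partial$ of $\EE$, and $\tilde\partial^2$ is the cup product with the above
cocycle.

The \v Cech complex of $\EE$ is a bounded complex of flat, hence free,
$A$-modules. It is therefore the direct sum of the minimal complex
\eqref{eqn:complex} and a contractible complex of free modules.
By assumption it has a lift $\partial'$ with $(\partial')^2=0$.
The difference $\tilde\partial-\partial'$ is given by a $k$-linear operator $h$
on the \v Cech complex of $E$, and $\tilde\partial^2=\partial h+h\partial$.
So $o$ acts as zero on the cohomology of $E$,
and $o=0$ by Lemma \ref{lem:injective}.
\end{proof}

Write $B=Q/J$, where $(Q,\fm)$ is a power series ring over $\Lambda$ and
$J\subset\fm^2+pQ$.
Lift the entries of $\tau$ and $\delta$ to $Q$,
and let $\fb_1$ and $\fb_2$ be the ideals generated by the respective lifts.
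Then $\fb_1\fb_2\subset J$.

Suppose that this inclusion is strict.
By Nakayama's lemma there is an ideal $J'$ with
$\fb_1\fb_2+\fm J\subset J'\subset J$ and $J/J'\cong k$.
By the Artin--Rees lemma,
$$
A':=Q/(J'+\fm^l)\longrightarrow A:=Q/(J+\fm^l)
$$
is a small extension for $l\gg0$.
The complex \eqref{eqn:complex} of $\EE_B\otimes A$ lifts to $A'$,
so the bundle lifts by Lemma \ref{lem:lifting}.
By versality, $B\to A$ lifts to $B\to A'$.
The composite $Q\to B\to A'$ and the projection $Q\to A'$ agree modulo the
kernel of $A'\to A$. Hence they agree on $\fm^2+pQ$.
It follows that the projection kills $J$, which is absurd.

Thus $J=\fb_1\fb_2$. In particular $Q/\fb_i=B/\fa_i$,
and this is a power series ring over $\Lambda$ by \S3.1.
Together with Lemma \ref{lem:curve} this gives (iv),
and Proposition \ref{prop:core} is proved.
\qed

\section{An application to Murphy's law}

To deduce the main theorem we need ideals $I$ with arbitrary $R_I$
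which satisfy the hypothesis of Proposition \ref{prop:core} (iv).

\begin{prop}\label{prop:ideal}
Let $R$ be as in Theorem $\ref{thm:mnev}$.
There exists a homogeneous ideal $I\subsetneq S$ of finite colength such that
$R_I\sim R$ and $\Hom_S(I,S/I)_{-4}=0$.
\end{prop}

The construction starts from distinct smooth connected curves
$T_1,\dots,T_s\subset\PP^3$.
Put $Y_a=T_1\cup\dots\cup T_a$ with its reduced structure, and let $J_a$ be its
saturated ideal. Put also $Y_0=\emptyset$, $J_0=S$ and $J_{s+1}=0$.
Choose $n_s>0$ so that every $J_a$ is $n_s$-regular,
and set $n_{a-1}=n_a+4$. We define
\begin{equation}\label{eqn:I}
I=\sum_{a=0}^s (J_a)_{\ge n_a}.
\end{equation}
Thus $I$ is zero in degrees less than $n_s$, agrees with $J_a$ in degrees
$n_a,\dots,n_a+3$, and agrees with $S$ from degree $n_0$ on.
By regularity, $(J_a)_{\ge n_a}$ is generated in degree $n_a$
and its relations are generated by linear ones.

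\begin{lem}\label{lem:chain}
For the ideal \eqref{eqn:I} the following hold.
\begin{enumerate}
\item The functor of graded deformations of $I$ is isomorphic to the functor of
deformations $\mathcal Y_1\subset\dots\subset\mathcal Y_s\subset\PP^3_A$
of the chain $Y_1\subset\dots\subset Y_s$.
\item $\Hom_S(I,S/I)_{-4}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Given a deformation of the chain, apply formula \eqref{eqn:I} to the
homogeneous ideals of the $\mathcal Y_a$.
The result is a graded deformation of $I$,
because $H^1(\II_{Y_a}(j))=0$ for $j\ge n_a$.

Conversely, let $I_A$ be a graded deformation, and let $K_a$ be the ideal
generated by $(I_A)_{n_a}$.
By Nakayama's lemma, $K_a$ agrees with $I_A$ in degrees $n_a,\dots,n_a+3$.
In particular, multiplication of $(I_A)_{n_a}$ by linear forms is a surjection of
free $A$-modules onto $(I_A)_{n_a+1}$.
Hence the linear relations of $(J_a)_{\ge n_a}$ lift to $K_a$.
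So $K_a$ has flat quotient and defines a deformation $\mathcal Y_a$ of $Y_a$.
We have $(K_a)_{n_{a-1}}\subset (I_A)_{n_{a-1}}$,
and thus $\mathcal Y_{a-1}\subset\mathcal Y_a$.
Nakayama's lemma also gives $(K_a)_j=H^0(\II_{\mathcal Y_a}(j))$ for $j\ge n_a$.
Therefore the two constructions are inverse to each other.

(2) Let $\varphi:I\to S/I$ have degree $-4$.
We show by descending induction on $a$ that $\varphi$ vanishes on
$(J_a)_{\ge n_a}$.
In degrees $n_a-4$ and $n_a-3$, the ring $S/I$ agrees with $S/J_{a+1}$.
Since $(J_a)_{\ge n_a}$ has a linear presentation,
the restriction of $\varphi$ to degrees $n_a$ and $n_a+1$ extends to a
homomorphism
$$
\psi:(J_a)_{\ge n_a}\longrightarrow (S/J_{a+1})(-4).
$$
The target has no non-zero submodule of finite length,
so it suffices to show that the induced map of sheaves is zero.

For $a=s$ this map lies in $\Hom(\II_{Y_s},\OO(-4))=H^0(\OO(-4))=0$.
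For $a<s$ it vanishes on $\II_{Y_{a+1}}$ by induction.
It thus factors through $\mathcal L:=\II_{Y_a}/\II_{Y_{a+1}}$,
which is a line bundle on $T_{a+1}$.
Since $Y_{a+1}$ is reduced, $\mathcal L$ is the largest subsheaf of
$\OO_{Y_{a+1}}$ supported on $T_{a+1}$.
So we obtain a map $\mathcal L\to\mathcal L(-4)$, and this is zero.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:ideal}$]
Take $Z$ and $q=(\{p_i\},\{l_j\})$ from Theorem \ref{thm:mnev},
and place the configuration in a plane $\Pi\subset\PP^3$.
Choose pairwise disjoint lines $\lambda_i\not\subset\Pi$ with $p_i\in\lambda_i$.
Whenever $p_i\in l_j$, let $\Pi_{ij}$ be the plane spanned by $\lambda_i$ and
$l_j$. These planes are distinct, and $\Pi_{ij}$ contains none of the other
lines.

Next choose general conics $\Gamma\subset\Pi$ and $\Gamma_{ij}\subset\Pi_{ij}$.
Then $\Gamma$ meets each $l_j$ in two points,
and $\Gamma_{ij}$ meets each of $\lambda_i$ and $l_j$ in two points.
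Only two of our curves pass through each such point,
and the conics have no other intersections with our curves.
Let $T_1,\dots,T_s$ be the lines $l_j$, followed by the lines $\lambda_i$,
followed by the conics.

Let $\mathcal K$ be the functor of deformations of the data
$(\Pi,p_i,l_j,\lambda_i,\Gamma,\Gamma_{ij})$ subject to the following
conditions: $p_i$, $l_j$ and $\Gamma$ lie in $\Pi$;
the incidences $p_i\in l_j$ and $p_i\in\lambda_i$ are preserved;
and $\Gamma_{ij}$ lies in the plane spanned by $\lambda_i$ and $l_j$.
The frame $p_1,\dots,p_4$ identifies the deformed plane $\Pi$ with $\PP^2_A$.
This defines a morphism from $\mathcal K$ to the formal neighborhood of $q$ in
$Z_\Lambda$. It is smooth, since an embedding of a plane, a line through a given
point, and a conic in a given plane can always be lifted.
By Lemma \ref{lem:chain}, it remains to identify $\mathcal K$ with the
deformation functor of the chain $Y_1\subset\dots\subset Y_s$.

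An element of $\mathcal K(A)$ gives deformations $\mathcal T_a$ of the $T_a$.
Let $\mathcal Y_a$ be the scheme-theoretic union of
$\mathcal T_1,\dots,\mathcal T_a$. There is an exact sequence
\begin{equation}\label{ses:union}
0\longrightarrow\OO_{\mathcal Y_a}\longrightarrow
\OO_{\mathcal Y_{a-1}}\oplus\OO_{\mathcal T_a}\longrightarrow
\OO_{\mathcal Y_{a-1}\cap\mathcal T_a}\longrightarrow0 .
\end{equation}
In each case $\mathcal Y_{a-1}\cap\mathcal T_a$ is a relative Cartier divisor on
$\mathcal T_a$.
For $T_a=l_j$ it is cut out by the product of the equations of the preceding
lines in $\Pi$.
For $T_a=\lambda_i$ it is the section $p_i$, or is empty.
For a conic it is a union of transversal intersections with coplanar lines.
By \eqref{ses:union} and induction, $\mathcal Y_a$ is a deformation of $Y_a$.

Conversely, let $(\mathcal Y_a)$ be a deformation of the chain.
The sheaf $\II_{\mathcal Y_{a-1}}/\II_{\mathcal Y_a}$ is a deformation of a
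line bundle on $T_a$. It is locally generated by one element,
so its annihilator defines a deformation $\mathcal T_a\subset\mathcal Y_a$ of
$T_a$.
The first map in \eqref{ses:union} is injective on the closed fiber.
By \S2.1 (b), $\mathcal Y_a$ is the union of $\mathcal Y_{a-1}$ and
$\mathcal T_a$, and their intersection is flat over $A$.
Hence each deformed conic meets the relevant deformed lines
in two disjoint sections.
A deformation of a conic lies in a unique plane, which therefore contains
these lines.

We keep the same letters for the deformed objects.
Define $\Pi$ to be the plane of $\Gamma$, and put $p_i=\lambda_i\cap\Pi$.
All the $l_j$ lie in $\Pi$.
For each prescribed incidence, $\lambda_i$ and $l_j$ lie in the plane of
$\Gamma_{ij}$. So they meet in a section, and this section must be $p_i$.
We have obtained an element of $\mathcal K(A)$.
The two constructions are mutually inverse, which completes the proof.
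\end{proof}

\vskip 3mm
\noindent
\underline{\bf Proof of Main Theorem}\quad
Take $I$ from Proposition \ref{prop:ideal},
and take $C$, $W_1$, $W_2$ from Proposition \ref{prop:core}.
Then $\widehat{\OO}_{W_1\cap W_2,[C]}\sim R$.
This ring is not formally smooth over $\Lambda$, while $W_1$ is smooth.
Hence $W_1\not\subset W_2$, and we already know that $W_2\not\subset W_1$.
So $W_1$ and $W_2$ are the irreducible components of $U_{\mathrm{red}}$.
Since the product of their ideals is zero,
the scheme $U$ coincides with $W_1$ outside $W_2$, and with $W_2$ outside $W_1$.
This proves (2) and (3).

For (1), we bring the ring $Q/\fb_1\fb_2$ of Proposition \ref{prop:core} (iv)
into normal form.
Choose sets of coordinates $\xi,y,z,\theta$ of $Q$ over $\Lambda$
such that $\fb_1=(\theta,y)$, and such that $z$ and $\theta$ define the
tangent space of $Q/\fb_2$. Then
$$
\fb_2=\bigl(\theta-\Phi(\xi,y),\ z-\Psi(\xi,y)\bigr)
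$$
for vectors $\Phi,\Psi$ with entries in $(p)+(\xi,y)^2$.
Replace $z$ by $z-\Psi(\xi,y)$, and replace $\theta$ by
$\theta-\Phi(\xi,y)+\Phi(\xi,0)$.
With $F=\Phi(\xi,0)$, we now have
$$
\fb_1=(\theta,y),\qquad \fb_2=(\theta-F,z),\qquad
\Lambda[[\xi]]/(F)\sim R .
$$
After adjoining free variables to $\xi$ and to $x$, we may assume that
$\Lambda[[\xi]]/(F)\cong\Lambda[[x]]/(f)$.
Both presentations have the minimal number of variables,
so this isomorphism lifts to $\Lambda[[\xi]]\cong\Lambda[[x]]$.
The vector $F$ then generates the ideal which is minimally generated by
$f_1,\dots,f_r$.
Hence $F=V\cdot(f_1,\dots,f_r,0,\dots,0)$ for an invertible matrix $V$
over $\Lambda[[x]]$.
Putting $(t_1,\dots,t_r,w)=V^{-1}\theta$, we obtain (1).
\qed

\vskip 3mm

Here are some special cases.

\begin{exmp}
(1) Take $R=\Lambda[[x]]/(x^l)$ with $l\ge2$.
Two smooth, generically reduced components of $H$ then meet along a smooth
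subscheme with contact of order exactly $l$.
In the same way, in characteristic zero,
every Artin local algebra defined over $\overline{\mathbb Q}$ is
the transversal structure of the intersection of two such components.

(2) Take $p>0$ and $X=\operatorname{Spec}\mathbb Z/p^l$.
The two components are disjoint in characteristic zero near $[C]$.
They have a common point over $\Lambda/p^l$ lifting $[C]$,
but none over $\Lambda/p^{l+1}$.

(3) The nilradical of the ring in Theorem \ref{thm:main} (1) is
$$
(\fb_1\cap\fb_2)/\fb_1\fb_2\cong\Tor_1^Q(Q/\fb_1,Q/\fb_2).
$$
It has square zero and is the first Koszul homology of the sequence
$f_1,\dots,f_r,0,\dots,0$, with one zero for each variable in $w$.
So whenever $R$ is not a complete intersection, $H$ is non-reduced at $[C]$,
although it is generically smooth along both components.
\end{exmp}

\begin{rem}\label{rem:graded}
Murphy's law for graded Hilbert schemes of points is due to Erman \cite{Erman};
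see also \cite[Theorem 5.1]{Jelisiejew} for five variables.
Those proofs truncate the ideal of a single subscheme supplied by
\cite{Vakil}, and Lemma \ref{lem:chain} (1) extends that device to a chain.
The chain allows us to work in four variables.
It also yields the vanishing in Lemma \ref{lem:chain} (2),
on which the determination of the local ring of $H$ depends.
\end{rem}

\section*{Appendix (Singularities of the closure of the ACM locus)}

In this appendix $p=0$.
Let $\overline H_{\mathrm{ACM}}$ be the reduced closure in $H$
of the locus of ACM curves.
By \cite{Ellingsrud} it is a union of components along which $H$ is
generically smooth.
It is smooth at the curves of Theorem \ref{thm:main}.
A different choice of $\alpha$ makes it arbitrarily singular.

\begin{appthm}
Let $X$ be a reduced equidimensional scheme of finite type over $\mathbb Q$,
and let $R$ be the complete local ring of $X_k$ at a $k$-point.
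Then $\widehat{\OO}_{\overline H_{\mathrm{ACM}},[C]}\sim R$
for some smooth connected curve $C$.
\end{appthm}
\begin{proof}
We may assume that the point is singular,
and that $X$ is closed of codimension $c$ in an affine space,
with ideal $\mathfrak p$.
Let $x$ denote coordinates centered at the given point.

{\em Step 1.} We realize $R$ on an extended Rees algebra.
Choose $g=(g_1,\dots,g_c)$ in $\mathfrak p$ generating $\mathfrak p$ at each
generic point of $X$.
Choose polynomials $\beta$ and $\Delta$ over $\mathbb Q$, vanishing at no generic
point of $X$, such that $\beta\mathfrak p\subset(g)$ and $\Delta$ lies in the
ideal of $c\times c$ minors of $\partial g/\partial x$.
There is a matrix $\Theta$ with
$(\partial g/\partial x)\,\Theta=\Delta\cdot\mathrm{id}$.
Put $h=\Delta^2\beta$. Then $(g):h^\infty=\mathfrak p$,
and $h$ vanishes at the given singular point.

We use the argument of Tougeron's implicit function theorem \cite{Tougeron}.
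By Taylor's formula,
$$
g(x+\Delta\beta\,\Theta\eta)=g(x)+h\cdot\bigl(\eta+\beta\,\kappa(x,\eta)\bigr),
\qquad \kappa\in(\eta)^2 .
$$
Let $u=(u_1,\dots,u_c)$ be new variables, and solve $\eta+\beta\kappa=-u$
in $k[[x,u]]$ with $\eta\in(u)$.
The substitution $x\mapsto x+\Delta\beta\,\Theta\eta$ is an automorphism of
$k[[x,u]]$.
It sends $g$ to $g-hu$, and it multiplies $\Delta$ and $\beta$ by units.
Hence the quotient of $k[[x,u]]/(g-hu)$ by its $h$-power torsion is isomorphic
to $R[[u]]$.
This quotient is a completion of $k[[x]][g/h]$.

Put $\mathfrak c=(g,h)$. Inverting $v=h/t$ in the extended Rees algebra
$k[[x]][t,\mathfrak c/t]$ gives $k[[x]][g/h][v^{\pm1}]$.
So this algebra has a $k$-point over $x=t=0$ whose complete local ring is
$\sim R$.

{\em Step 2.} By Proposition \ref{prop:ideal}, choose $I$ with
$R_I\sim k[[x]]/\mathfrak c$.
Let $P$ be the complete local ring at $(d_1,d_2)$ of the affine space of all
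pairs $(d_1',d_2')$, and let $\mathfrak s\subset P$ be generated by the
coefficients of $d_1'd_2'$.
By Claim \ref{claim:intersection}, $P/\mathfrak s\sim k[[x]]/\mathfrak c$.
Therefore the pairs $(P,\mathfrak s)$ and $(k[[x]],\mathfrak c)$ become
isomorphic after operations of two kinds:
adjoining a variable $y$ to the ring only, or to both the ring and the ideal.
On the complete local rings of the extended Rees algebra,
these operations adjoin one free variable, coming from $y$ or from $y/t$.
Hence $P[t,\mathfrak s/t]$ has a $k$-point over the closed point of $P$ and over
$t=0$ whose complete local ring $R'$ satisfies $R'\sim R$.
Let $\alpha_0\in\Hom(L_2,\OO)$ be the value of $-d_1'd_2'/t$ at this point.

{\em Step 3.} Choose $\alpha_1:L_2\to\OO(1)^l$ injective on every fiber.
Apply the construction of \S3 with $N=\OO\oplus\OO(1)^l$ and
$\alpha=(\alpha_0,\alpha_1)$.
Now $t$ is a single variable, and \eqref{eqn:monad equation} reads
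$d_1'd_2'+t\alpha_0'=0$.
Thus the ring of $\mathcal M$, modulo its $t$-power torsion,
is a power series ring over $R'$.

By \S3.2 and \eqref{eqn:product}, the ACM locus near $[C]$ is the open
subscheme $W_2\setminus W_1$ of $H$, and it is reduced by \cite{Ellingsrud}.
Its closure is obtained from $W_2$ by removing the sections annihilated by a
power of the ideal of $W_1$.
This operation commutes with flat base change.
By Lemma \ref{lem:curve} and Claim \ref{claim:D2}, it corresponds to removing
the $t$-power torsion from the ring of $\mathcal M$.
We conclude that
$\widehat{\OO}_{\overline H_{\mathrm{ACM}},[C]}\sim R'\sim R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB}
E. Ballico and G. Bolondi,
Deficiency modules and specializations,
{\em Proc. Amer. Math. Soc.} {\bf 108} (1990), 43--48.

\bibitem{EH}
Ph. Ellia and R. Hartshorne,
Smooth specializations of space curves: questions and examples,
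in {\em Commutative algebra and algebraic geometry (Ferrara)},
Lecture Notes in Pure and Appl. Math. {\bf 206}, Dekker, 1999, 53--79.

\bibitem{Ellingsrud}
G. Ellingsrud,
Sur le sch\'ema de Hilbert des vari\'et\'es de codimension $2$ dans $\PP^e$
\`a c\^one de Cohen--Macaulay,
{\em Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 8} (1975), 423--431.

\bibitem{Erman}
D. Erman,
Murphy's law for Hilbert function strata in the Hilbert scheme of points,
{\em Math. Res. Lett.} {\bf 19} (2012), 1277--1281.

\bibitem{HS}
M. Haiman and B. Sturmfels,
Multigraded Hilbert schemes,
{\em J. Algebraic Geom.} {\bf 13} (2004), 725--769.

\bibitem{Jelisiejew}
J. Jelisiejew,
Elementary components of Hilbert schemes of points,
{\em J. London Math. Soc.} {\bf 100} (2019), 249--272.

\bibitem{Kleiman}
S. L. Kleiman,
Geometry on Grassmannians and applications to splitting bundles and
smoothing cycles,
{\em Publ. Math. IH\'ES} {\bf 36} (1969), 281--297.

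\bibitem{Kleppe06}
J. O. Kleppe,
The Hilbert scheme of space curves of small diameter,
{\em Ann. Inst. Fourier} {\bf 56} (2006), 1297--1335.

\bibitem{Kleppe12}
J. O. Kleppe,
The Hilbert scheme of Buchsbaum space curves,
{\em Ann. Inst. Fourier} {\bf 62} (2012), 2099--2130.

\bibitem{LV}
S. H. Lee and R. Vakil,
Mn\"ev--Sturmfels universality for schemes,
in {\em A celebration of algebraic geometry},
Clay Math. Proc. {\bf 18}, Amer. Math. Soc., 2013, 457--468; arXiv:1202.3934.

\bibitem{MDP}
M. Martin-Deschamps and D. Perrin,
{\em Sur la classification des courbes gauches},
Ast\'erisque {\bf 184--185} (1990).

\bibitem{Mumford}
D. Mumford,
Further pathologies in algebraic geometry,
{\em Amer. J. Math.} {\bf 84} (1962), 642--648.

\bibitem{Nasu}
H. Nasu,
Obstructions to deforming space curves and non-reduced components of the
Hilbert scheme,
{\em Publ. Res. Inst. Math. Sci.} {\bf 42} (2006), 117--141.

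\bibitem{Rao}
A. P. Rao,
Liaison among curves in $\PP^3$,
{\em Invent. Math.} {\bf 50} (1979), 205--217.

\bibitem{Schlessinger}
M. Schlessinger,
Functors of Artin rings,
{\em Trans. Amer. Math. Soc.} {\bf 130} (1968), 208--222.

\bibitem{Sernesi}
E. Sernesi,
Un esempio di curva ostruita in $\PP^3$,
{\em Seminario di variabili complesse}, Bologna, 1981, 223--231.

\bibitem{Tougeron}
J.-C. Tougeron,
{\em Id\'eaux de fonctions diff\'erentiables},
Springer, 1972.

\bibitem{Vakil}
R. Vakil,
Murphy's law in algebraic geometry: badly-behaved deformation spaces,
{\em Invent. Math.} {\bf 164} (2006), 569--590; arXiv:math/0411469.

\end{thebibliography}

\end{document}
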